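\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\LL{\mathbb{L}}
\def\PP{\mathbb{P}}
\def\Pc{\mathcal{P}}
\def\Ac{\mathcal{A}}
\def\Gc{\mathcal{G}}
\def\ka{\kappa}
\def\sm{\setminus}

\title{Critical orbit relations define irreducible hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every degree $d\ge 3$, each critical orbit relation defines an irreducible hypersurface in the moduli space of polynomials with marked critical points. The same holds for rational maps of degree $d\ge3$ with a critical point of given preperiod and period. For cubic polynomials this yields the exact list of special curves. Each of them, like the line of symmetric cubic polynomials, has a connected connectedness locus.
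\end{abstract}

\maketitle

\section{Introduction}

Spaces of polynomials of degree $d\ge3$ are usually explored along dynamically defined slices, with the quadratic family as a guide. There the theory starts from the connectedness of the Mandelbrot set \cite{DH}. Blokh, Oversteegen, Selinger, Timorin and Vejandla \cite{BOSTV} proved the analogous statement for the symmetric cubic polynomials $z^3-3c^2z$, and built a laminational model on it. Their slice is a line. The other natural slices are curves of rapidly growing degree, and for them it is not even clear that the slice itself is connected.

Let us recall what these slices are. A curve of cubic polynomials is \emph{special} if it is irreducible and contains infinitely many postcritically finite maps. By theorems of Favre--Gauthier \cite{FG} and Ghioca--Ye \cite{GY}, a special curve is either the symmetric line or a component of the locus where a \emph{critical orbit relation} holds. In any degree there are two kinds of such relations. A critical point has \emph{type $(k,n)$} if it has exact preperiod $k\ge0$ and exact period $n\ge1$. Two critical points $c_1,c_2$ have a \emph{collision of type $(m,n)$} if $f^m(c_1)=f^n(c_2)$ and, when $m,n\ge1$, also $f^{m-1}(c_1)\ne f^{n-1}(c_2)$. The classification leaves open how many components each relation has.

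Milnor \cite[Question 5.3]{Mil} asked whether the cubic polynomials of type $(0,n)$ form an irreducible curve, and Arfeux and Kiwi \cite{AK} proved that they do. Buff, Epstein and Koch \cite{BEK} stated the conjecture for all types $(k,n)$ and proved it for $n=1$. Patra proved it for $n=2$ in \cite{Pa1}, and studied $n=1$ in prime degrees in \cite{Pa2}. Here we treat both kinds of relations in all degrees.

\begin{main}
Let $d\ge3$. Each of the following is an irreducible subset of the corresponding moduli space of maps with marked critical points:
\begin{enumerate}
\item the polynomials of degree $d$ with a critical point of a given type $(k,n)$;
\item the polynomials of degree $d$ with a collision of a given type $(m,n)$, except that this set is empty for $d=3$, $m=n=1$;
\item the rational maps of degree $d$ with a critical point of a given type $(k,n)$.
\end{enumerate}
\end{main}

It follows that every special cubic curve has a connected connectedness locus (Corollary \ref{c:special}). We do not address local connectivity, several simultaneous relations, or collisions for rational maps.

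The proof rests on residues. Each branch at infinity of a relation has a kneading word. The residue theorem, applied to \emph{one} irreducible component, forces the words to occur on that component in fixed proportions. Some word belongs to only one branch (in one case, to two), so there is no room for a second component.

Several ingredients are not new. The study of branches at infinity through Puiseux series comes from \cite{Ki,BKM}. The transversality argument is that of Thurston, Epstein and Levin; see \cite{BT,Le}. Lengthening the longest run of a kneading word is a step in \cite{AK,BT,LS}. Limits of periodic rays, which appear in Section \ref{s:par}, were studied in \cite{PZ}. Intersecting with the polynomial locus was used for quadratic rational maps in \cite{Ra}.

\section{Notation and preliminaries}

Basic facts on external rays and parabolic points are used freely; see \cite{DH,MilB}. Fix $d\ge3$. Let $\Pc$ be the space of polynomials
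$$f(z)=v+a_2z^2+\dots+a_{d-1}z^{d-1}+z^d\qquad(a_d=1)$$
with marked critical point $0$. Let $\Pc'$ be the space of these polynomials with a second marked critical point $c$, so that $f'(z)=d\,z(z-c)b(z)$ with $b$ monic. Both spaces are products of a \emph{base} $\C^{d-2}$ and the $v$-line, and both map finitely onto their moduli spaces. Put
$$z_j=f^j(0),\quad w_j=f^j(c),\quad u(z)=\frac{f'(z)}{z},\quad \Delta(x,y)=\frac{f(x)-f(y)}{x-y}.$$
Put also $D_j=f'(z_1)\cdots f'(z_j)$, with $D_0=1$. For $j\ge1$ the polynomial $z_j$ is monic in $v$, and $\partial_vz_j=D_{j-1}\sum_{i<j}1/D_i$.

Let $S_{k,n}\subset\Pc$ and $C_{m,n}\subset\Pc'$ be the closures of the loci in parts (1) and (2) of the Main Theorem. Having type $(k,n)$ is an open condition on $\{z_{k+n}=z_k\}$, so $S_{k,n}$ is a union of components of this hypersurface.

\subsection{Transversality}
By a \emph{functional} we mean a finite linear combination of evaluations $\phi\mapsto\phi^{(i)}(p)$, written $\delta_p,\delta'_p,\delta''_p,\dots$. We require $i$ to be at most the order of vanishing of $f'$ at $p$, except that $i=1$ is also allowed along a cycle with multiplier of modulus $1$. A functional is \emph{invariant} if it kills $\xi\circ f-f'\xi$ for all holomorphic germs $\xi$.

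For $j\ge1$, the variation of $z_j$ under a variation $\dot f$ of $f$ is given by the functional
$$\beta_j=\sum_{i<j}(f^{j-1-i})'(z_{i+1})\,\delta_{z_i}.$$
It sends $\xi\circ f-f'\xi$ to $\xi(z_j)$. The same applies to $w_j$.

\begin{lemma}\label{l:trans}
Let $\beta$ be an invariant functional, and $E$ a set of multiple critical points. Suppose that $\beta$ kills all polynomials of degree $<d$ whose derivative vanishes on $E\cup\{0\}$. Then $\beta$ is a combination of those $\delta'_p$ for which $p\in E\cup\{0\}$ and $f''(p)=0$.
\end{lemma}

\begin{proof}
Some functional $\beta-\sum_{p\in E\cup\{0\}}\lambda_p\delta'_p$ kills all polynomials of degree $<d$. Applying it to $1-f'$ gives $\lambda_0f''(0)=0$. If $p$ is a multiple critical point, then $\delta'_p$ is invariant. So it suffices to show that an invariant $\beta$ killing all polynomials of degree $<d$ is zero.

Let $R(z)=\beta\bigl(1/(z-\cdot)\bigr)$ and $Q=f'R$. By assumption, $Q(z)=\beta\bigl(f'(\cdot)/(z-\cdot)\bigr)$. Partial fractions and invariance give
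$$\sum_{f(y)=x}\frac{Q(y)}{f'(y)^2}=\beta\Bigl(\frac1{x-f(\cdot)}\Bigr)=Q(x).$$
Hence $\int_A|Q|\le\int_{f^{-1}(A)}|Q|$ for every measurable $A$. The poles of $Q$ are simple, apart from possible double poles on the neutral cycle. Let $V$ be a large disk, and $U$ a union of round disks of radii comparable to $\varepsilon$ that is invariant under the linear parts of $f$ along the cycle. The set $U\sm f^{-1}(U)$ has area $O(\varepsilon^3)$, and $|Q|=O(\varepsilon^{-2})$ on it. Taking $A=V\sm U$ and $\varepsilon\to0$, we get $\int_{V\sm f^{-1}(V)}|Q|=0$. Thus $R=0$ and $\beta=0$.
\end{proof}

\subsection{Traces}
Let $g$ be monic of degree $d$, with a double root at $0$ and no other multiple roots. The \emph{slice} of $g$ is the plane of polynomials
$$f(z)=t^dg(z/t)+v.$$
In $\Pc'$ we require $g'(1)=0$ and put $c=t$. Let $\LL$ be the field of Puiseux series in $1/t$, with its non-archimedean absolute value, $|t|>1$. We write $x\sim y$ if $|x-y|<|y|$, and $o(1)$ for elements of modulus $<1$. If $|x|\le1$, then $[x]\in\C$ is the constant term of $x$.

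Let $F$ be a polynomial on $\Pc$ or $\Pc'$ with constant leading coefficient in $v$. Let $Y$ be a union of irreducible components of $\{F=0\}$. It is finite over the base. A \emph{root of $Y$} is a series $v\in\LL$ with $(t,v)\in Y$. The roots describe the intersection of $Y$ with the slice for large $t$, and every component has a root.

\begin{definition}
A polynomial $h$ is \emph{adjoint} at a point of $Y$ if near that point $F=GH$, where $G$ is a reduced equation of $Y$ and $h$ lies in the ideal $(G,H)$.
\end{definition}

Where $dF\ne0$, every polynomial is adjoint.

\begin{lemma}\label{l:trace}
Let $h$ be adjoint either at all points of $Y$ in the slice, or outside a subset of codimension $2$ in $Y$. If $F_v\ne0$ and $|th/F_v|\le1$ at all roots of $Y$, then $\sum[th/F_v]=0$, the sum being over these roots.
\end{lemma}

\begin{proof}
Consider the sum of $h/F_v$ over the fibers of $Y$. If $h\equiv h'H$ modulo $G$ near a point, then the nearby points contribute $\frac1{2\pi i}\oint (h'/G)\,dv$, which is holomorphic on the base. Hence the sum restricts to a polynomial in $t$; in the second case we use Hartogs' theorem. This polynomial is $O(1/t)$, so it is zero.
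\end{proof}

\begin{lemma}\label{l:grid}
Let $r_1,\dots,r_s$ be polynomials with simple roots, and $\mu$ a function on the product of their sets of roots. Suppose that $\mu$ is orthogonal to all monomials $\prod x_j^{e_j}$ with $e_j<\deg r_j$, except the one of top degree. Then $\mu$ is a constant multiple of $\prod1/r_j'(x_j)$.
\end{lemma}

\begin{proof}
These monomials span a hyperplane in the space of functions on the product. By Lagrange interpolation, $\prod1/r'_j(x_j)$ is orthogonal to it.
\end{proof}

\section{Dynamics at infinity}\label{s:inf}

In this section $f(z)=t^dg(z/t)+v$ acts on $\LL$. Put $r(z)=g(z)/z$ and $\bar u(z)=g'(z)/z$. The \emph{alphabet} $\Ac$ is the set of the $d-1$ roots of $r$. Note that
\begin{equation}\label{e:two}
\bar u(0)=2r'(0),\qquad \bar u(\alpha)=r'(\alpha)\quad\text{for }\alpha\in\Ac\sm\{0\}.
\end{equation}

If $|z|>|t|$ and $|z|\ge|v|$, then $|f(z)|=|z|^d$. So a bounded orbit of $0$ stays in the disk $|z|\le|t|$. Let $|v|\le|t|$. If $|z|,|f(z)|\le|t|$, then $\alpha=[z/t]$ lies in $\Ac$; we call it the \emph{letter} of $z$. The following facts come from the Taylor expansion of $g$ at $\alpha$.
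\begin{itemize}
\item[(a)] We have $u(z)\sim t^{d-2}\bar u(\alpha)$, so $|f'(z)|=|t|^{d-2}|z|=|a_2z|$.
\item[(b)] If $0<|z'-z|<|z|$, then $f(z')-f(z)\sim f'(z)(z'-z)$. The closed disk of radius $\varepsilon\le|z|$ about $z$ maps onto a closed disk of radius $\varepsilon|f'(z)|$.
\item[(c)] If $\alpha=0$, then $f(z)=v+a_2z^2(1+o(1))$ and $|z|\le1$.
\item[(d)] If $z,z'$ have the same letter, then $|z-z'|\le1$. If moreover $|f(z)-f(z')|\le1$, then $|z^2-z'^2|<1$.
\end{itemize}
We will also use the following.
\begin{itemize}
\item[(e)] A polynomial in $t,v$ that has modulus $<1$ at all roots of $Y$ vanishes at them.
\end{itemize}
Indeed, the symmetric functions of its values are polynomials in $t$.

\begin{lemma}\label{l:exp}
Suppose that $z_1,\dots,z_p$ are nonzero and have letters.
\begin{enumerate}
\item If $|z_i/D_{i-1}|$, $1\le i\le p$, is smallest at $i=j$, then $|D_p|\ge|D_j||D_{p-j}|$.
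\item If $p$ is the least positive index with $|D_p|\le1$, then for $|z|\le|z_p|$ we have $f^i(z)\sim z_i$ for $0<i<p$, and
$$f^p(z)=z_p+a_2D_{p-1}z^2(1+o(1)).$$
In particular, $f^p$ maps the disk $|z|\le|z_p|$ into itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the closed disk of radius $\varepsilon=|z_j/D_{j-1}|$ about $v$. By (b), $f^i(V)$ is a disk of radius $\varepsilon|D_i|$ for $i\le p$. Since $0\in f^{j-1}(V)$, we have $v\in f^j(V)$. The Schwarz lemma for $f^{p-j}:f^j(V)\to f^p(V)$ at the point $v$ gives (1).

In (2), the minimum is attained only at $j=p$, by (1). If $|z|\le|z_p|$, then $|f(z)-v|\le|a_2z_p^2|=|D_p|\varepsilon\le\varepsilon$. So $f(z)\in V$, and (b) applies.
\end{proof}

Now let $0$ have type $(k,n)$ and put $N=k+n$. Denote the letter of $z_j$ by $\ka_j$, so that $\ka_0=0$. The \emph{word} of $v$ is $\ka=(\ka_1,\dots,\ka_{N-1})$. Define
$$T=\partial_v(z_N-z_k)/D_{N-1}.$$
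If $k=0$, then $T=\sum_{i<n}1/D_i$. If $k\ge1$ and $\rho=D_{N-1}/D_{k-1}$ is the multiplier of the cycle, then $T=\sum_{i<N}1/D_i-\rho^{-1}\sum_{i<k}1/D_i$. Set $P_\gamma(Z)=Z^2+\gamma$ and $A_l(\gamma)=P_\gamma^{l+1}(0)+P_\gamma^l(0)$.

\begin{lemma}\label{l:T}
We have $|T|=1$ and $|D_i|\ge1$ for $i<N$. Moreover, one of the following holds.
\begin{enumerate}
\item $|D_i|>1$ for $0<i<N$, and $[T]=1$.
\item For some $p\mid n$, the sequence $\ka_0,\ka_1,\dots$ is $p$-periodic, and for $i<N$ we have $|D_i|=1$ exactly when $p\mid i$. If $k\ge1$ and $p=n$, then $k-1=ln$ with $l\ge1$, the number $\gamma=[D_n]/2$ is a nonzero root of $A_l$, and $[1/T]=(P_\gamma^l)'(\gamma)/A_l'(\gamma)$.
\end{enumerate}
\end{lemma}

In case (2) we call $v$ \emph{renormalizable}.

\begin{proof}
Suppose that $|D_i|>1$ for all $i\ge1$ with $D_i\ne0$. If $k=0$, this is case (1). Let $k\ge1$. If $|\rho|\le1$, then $|D_i|$ is bounded, and $|z_i/D_{i-1}|$ attains its minimum over all $i\ge1$ at some $j$. Lemma \ref{l:exp}(1) gives $|D_{sj}|\ge|D_j|^s$ for all $s$, a contradiction. So $|\rho|>1$, and (1) holds.

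Otherwise Lemma \ref{l:exp}(2) applies for some $p$. Use the coordinate $Z=a_2D_{p-1}z$, and let $Z_s$ correspond to $z_{sp}$. Then $|Z_1|=|D_p|\le1$, and $f^p(Z)=Z_1+Z^2(1+o(1))$ for $|Z|\le|Z_1|$. Suppose that $s\ge1$ is the least index with $|Z_s|<1$, and that $Z_s\ne0$. Then $f^{sp}(Z)=Z_s+\lambda Z^2(1+o(1))$ for $|Z|\le|Z_s|$, with $|\lambda|=1$. This is an injective contraction of the disk $\{Z\sim Z_s\}$ that moves $Z_s$. Thus $0$ has an infinite orbit, which is false.

Hence each $Z_s$ is zero or has modulus $1$. Put $\gamma=[Z_1]=[D_p]/2$. The critical point of $P_\gamma$ is periodic if $k=0$ and strictly preperiodic if $k\ge1$. As long as the orbit has not returned to $0$, we have $[D_{sp}]=(P^s_\gamma)'(\gamma)\ne0$ and $|D_{sp+i}|=|D_i|>1$ for $0<i<p$. It follows that $p\mid n$: for $k=0$ because $z_n=0$, and for $k\ge1$ because $|\rho|$ must equal $1$.

For $k=0$ we get $[T]=\sum_{s<n/p}1/(P^s_\gamma)'(\gamma)$. For $k\ge1$ we get $[T]=(1-1/[\rho])\sum_{s\ge0}1/(P^s_\gamma)'(\gamma)$, where $[\rho]$ is a power of a repelling multiplier. Both sums are nonzero, by transversality at postcritically finite quadratic polynomials \cite{DH,DH2}. So $|T|=1$.

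Finally let $k\ge1$ and $p=n$. The distinct points $z_{k-1},z_{N-1}$ have the same image. By (b) and (c), this forces $k-1=ln$ with $l\ge1$, and $Z_{l+1}\sim-Z_l$. Therefore $A_l(\gamma)=0$, and
$$[T]\,(P_\gamma^{l+1})'(\gamma)=\partial_\gamma\bigl(P_\gamma^{l+1}(0)^2-P_\gamma^l(0)^2\bigr)=2P_\gamma^{l+1}(0)A'_l(\gamma).$$
This is the stated formula.
\end{proof}

If two parameters $v,v'$ of type $(k,n)$ satisfy $z_j\sim z'_j$ for $0<j<N$, then (b) gives
\begin{equation}\label{e:uniq}
|f'(z_j)|\,|z_j-z'_j|\le\max\bigl(|z_{j+1}-z'_{j+1}|,\ |z_1-z'_1|\bigr).
\end{equation}
Taking $j$ with the largest difference, we obtain the next lemma.

\begin{lemma}\label{l:uniq}
If $z_j\sim z'_j$ and $|f'(z_j)|>1$ for $0<j<N$, then $v=v'$. In particular, a word without zeros belongs to at most one parameter of type $(k,n)$.\qed
\end{lemma}

\section{Periodic critical points}\label{s:per}

In Sections \ref{s:per}--\ref{s:pre} we use the slice given by $g'(z)=d\,z(z-2/3)^{d-2}$. Its maps have a single \emph{free} critical point $2t/3$. The coordinate $t$ extends to $\Pc$ as a multiple of $a_{d-1}$. For $d=3$ we have $f(z)=z^2(z-t)+v$ and $\Ac=\{0,1\}$. Fix a nonzero letter $\alpha$.

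\begin{theorem}\label{t:per}
The hypersurface $S_{0,n}$ is irreducible.
\end{theorem}

\begin{proof}
We may assume $n\ge2$. Let $F=z_n$. We claim that $dF\ne0$ where $F=0$. If $f''(0)\ne0$, then $dF$ is given by the invariant functional $\beta_n+\delta'_0/f''(0)$, and Lemma \ref{l:trans} applies. If $f''(0)=0$, then the variation $1-f'$ is tangent to $\Pc$, and $dF$ takes the value $1$ on it. Thus all polynomials are adjoint, and all points of $S_{0,n}$ have type $(0,n)$.

Let $Y$ be a component of $S_{0,n}$. To each root attach the weights $\omega_i=[1/(TD_i)]$, $0\le i<n$. Their sum is $1$. Let $h=z_{i+1}\cdots z_{n-1}\chi$, where $\chi$ is homogeneous of degree $(d-2)(n-1-i)-1$ in $t,z_{i+1},\dots,z_{n-1}$. Then
$$\frac{h}{F_v}=\frac1{TD_i}\cdot\frac{\chi}{u(z_{i+1})\cdots u(z_{n-1})}.$$
Apply Lemmas \ref{l:trace} and \ref{l:grid} together with \eqref{e:two}. The sum of $\omega_i$ over the roots of $Y$ with prescribed letters $\ka_{i+1},\dots,\ka_{n-1}$ equals $\lambda_i2^{\nu_i}$. Here $\lambda_i$ is a constant and $\nu_i$ is the number of zeros among these letters.

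Let $i>0$ and $\ell=\gcd(i,n)$. By Lemma \ref{l:T}, $\omega_i\ne0$ only if $\ka_0,\ka_1,\dots$ is $\ell$-periodic. Such a sequence is determined by $\ka_{i+1},\dots,\ka_{n-1}$. It also has $\ka_{n-\ell}=0$, so $\lambda_i=0$ unless $i=n-\ell$. Summing over $i$, we find that the number of roots of $Y$ with a given word is
\begin{equation}\label{e:count}
\sum_\ell\lambda_{n-\ell}\,2^{\nu_{n-\ell}},
\end{equation}
where $\ell\mid n$ runs over the periods of the cyclic word $(0,\ka_1,\dots,\ka_{n-1})$.

If $\lambda_0\ne0$, then $Y$ has a root with word $(\alpha,\dots,\alpha)$. By Lemma \ref{l:uniq} at most one component has this property. It remains to exclude $\lambda_0=0$.

In that case choose $\ell\mid n$, $\ell<n$, maximal under divisibility with $\lambda_{n-\ell}\ne0$. Let $\zeta$ be an $n$-th root of unity whose order is a proper multiple of $\ell$. By \eqref{e:count}, the cyclic word of each root of $Y$ has a period $\ell'$ with $\zeta^{\ell'}\ne1$. By (d), $|z^2_{j+\ell'}-z_j^2|<1$ for all $j$. Therefore $\sum_{j\in\Z/n}\zeta^jz_j^2$ has modulus $<1$ at all roots, and vanishes by (e). Setting $\varepsilon_j=z^2_{j+\ell}-z_j^2$, we obtain
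\begin{equation}\label{e:fourier}
\textstyle\sum_{j\in\Z/n}\zeta^j\varepsilon_j=0.
\end{equation}

By \eqref{e:count}, $Y$ has a root with $\ka_j=0$ for $\ell\mid j$ and $\ka_j=\alpha$ otherwise. We claim that at this root $\max|\varepsilon_j|$ is positive and is attained in only one residue class modulo $\ell$. For $\ell=1$ this is clear. For $\ell\ge2$ put $M=\max_i|z_{i\ell}|>0$. By (b), the maximum of $|\varepsilon_j|$ over $j\equiv-s$, where $0<s<\ell$, is $|t|^{1-s(d-1)}M$. Also $|a_2z_{i\ell}^2|=|z_{i\ell+1}-z_1|<M$. So the maximum over $j\equiv0$ is at most $M^2<|t|^{2-d}M$. Thus the class of $-1$ dominates.

Divide the $\varepsilon_j$ by a largest one and take constant terms. We get a nonzero sequence with zero sum, supported on one class modulo $\ell$. As a function on $\Z/(n/\ell)$, it has a nonzero Fourier coefficient at some root of unity $\eta$ of order $q>1$. Choose $\zeta$ of order $\ell q$ with $\zeta^\ell=\eta$. This contradicts \eqref{e:fourier}.
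\end{proof}

\section{Parabolic polynomials}\label{s:par}

In this section and the next, $k\ge1$ and $Y$ is a union of components of $S_{k,n}$. Put
$$x=z_{k-1},\qquad y=z_{N-1},\qquad \Delta=\Delta(x,y),\qquad F=z_N-z_k=(y-x)\Delta.$$
Then $\Delta=0$ on $Y$. Unlike in the periodic case, $Y$ can meet other components of $\{F=0\}$.

\begin{definition}
A \emph{satellite point} is a point of $Y$ in the slice at which $x\ne y$ and $z_k$ has period $n'<n$.
\end{definition}

\begin{lemma}\label{l:adj}
Let $\chi$ lie in the ideal $(x-y,u(y))$, and let $h=z_1\cdots z_{N-1}\chi$. Then $h$ is adjoint at all points of $Y$ in the slice other than satellite points.

At a satellite point, the multiplier of the cycle is a root of unity of order $q=n/n'$, and each point of the cycle has exactly $q$ petals. There $h$ is adjoint if $\chi$ lies in the ideal generated by the differences $z_i-z_j$ with $i,j\ge k$ and $i\equiv j\pmod{n'}$.
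\end{lemma}

\begin{proof}
We consider four cases.

(1) \emph{$x\ne y$ and the period is $n$.} The points $z_0,\dots,z_{N-1}$ are distinct. The invariant functional $\beta_N-\beta_k$ contains $\delta_y$ with coefficient $1$. By Lemma \ref{l:trans}, $dF\ne0$.

(2) \emph{$x=y\ne0$.} Then $y$ is the free critical point. The functional $d\Delta=\delta'_y+\frac12f''(y)(\beta_{k-1}+\beta_{N-1})$ is invariant, so $d\Delta\ne0$ on $\Pc$. Take $G=\Delta$ and $H=y-x$. Since $yu(y)=f'(y)\equiv\Delta$ modulo $x-y$, we have $y\chi\in(x-y,\Delta)$.

(3) \emph{$x=y=0$.} Let $p$ be the period of $0$. Then $y/z_p$ is holomorphic with value $1$ at our point, and so is $x/z_p$ if $k\ge2$. The holomorphic function $G=\Delta/z_p$ vanishes on $Y$. Its value at our point is $2a_2$, or $a_2$ if $k=1$. Hence $t=0$. There $dG=2\,da_2+3a_3\,dz_p$, or $da_2+a_3\,dz_p$ if $k=1$. We have $\partial_vz_p\ne0$, since it is an algebraic integer congruent to $1$ modulo $d$. So $dG\ne0$, and we take $H=(y-x)z_p$. If $k\ge2$, then $xy\chi\in(x(x-y),\Delta)\subset(G,H)$. If $k=1$, then $\chi\in(y,a_2)=(y,G)$, so $y\chi\in(G,H)$.

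(4) \emph{A satellite point.} Cycles of period $n$ accumulate on the cycle, so its multiplier $\lambda$ is a root of unity, of order $q$ say. Only one critical orbit is infinite, so there are exactly $q$ petals. Hence the nearby fixed points of $f^n$ have period $n'$ or $n'q$, and $n=n'q$.

Let $\eta$ be the continuation of the point $z_k$ of period $n'$. Write $f^n(z)-z=(z-\eta)E(z)$, and take $G=E(z_k)$, $H=z_k-\eta$. We have $E(\eta)=\lambda^q-1$. Since $q\ge2$, we also have $E'(\eta)=0$ at our point. So $dG=d(\lambda^q)$. This is an invariant functional with nonzero terms $\delta'$ along the cycle, so $dG\ne0$ by Lemma \ref{l:trans}. Finally, $z_i\equiv f^{i-k}(\eta)$ modulo $H$ for $i\ge k$, so the given differences lie in $(H)$.
\end{proof}

If the free critical point escapes, only case (1) can occur. In particular, all roots of $Y$ have type $(k,n)$. Call a word \emph{primitive} if the cyclic word $(\ka_k,\dots,\ka_{N-1})$ has least period $n$.

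\begin{lemma}\label{l:seed}
If $Y$ has a satellite point $f_0$, then some root of $Y$ has a primitive word.
\end{lemma}

\begin{proof}
In this proof we work over $\C$. Let $Y_0$ be the curve cut out of $Y$ by the slice, $c$ the free critical point, and $\Gc_f$ the Green function of $f$. If $f\in Y_0$ and $c$ escapes, then $\{\Gc_f<\Gc_f(c)\}$ has $d-1$ components, which we call \emph{lobes}. The partition of the marked cycle among the lobes is locally constant in $f$. Each component of the escape locus in $Y_0$ is unbounded, by the maximum principle. For large $t$, lobes correspond to letters. So it suffices to find one $f$ for which the sequence of lobes along the marked cycle has least period $n$.

\emph{Step 1: a periodic ray breaks.} An external ray $R_\theta$ of period $n$ lands on the parabolic cycle of $f_0$. Suppose that it stays smooth on a local branch of $Y_0$ through $f_0$. By Vitali's theorem, its landing point is holomorphic on this branch. The derivative of $f^n$ there has modulus at least $1$ and equals $1$ at $f_0$, so it is constant. Then all maps in a component of $Y_0$ have a parabolic cycle, which is false for large $t$. Hence, after replacing $\theta$ by an angle in its cycle, there are $f_i\to f_0$ in $Y_0$ for which $R_\theta$ hits $c$.

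\emph{Step 2: the two sides of the ray.} Put $s_i=\Gc_{f_i}(c)$; then $s_i\to0$. Let $\psi_i(\omega)$ be the point with B\"ottcher coordinate $e^{\omega+2\pi i\theta}$. The map $\psi_i$ is defined on the right half-plane minus horizontal slits. These have length $s_id^{-j}$ and lie at heights $2\pi(\theta'-\theta)$, where $d^{j+1}\theta'\equiv d\theta$ modulo $1$. If $\theta'\ne\theta$, then $|\theta'-\theta|\ge d^{-j-1}/(d^n-1)$. So for large $i$ the map $\psi_i$ is holomorphic on the sectors $\Sigma^\pm=\{0<\pm\operatorname{Im}\omega<\operatorname{Re}\omega\}$, and $\psi_i(d^n\omega)=f_i^n(\psi_i(\omega))$ there.

By the usual landing argument for periodic rays, the curves $s\mapsto\psi_i(se^{\pm\pi i/8})$ land at fixed points $p_i^\pm$ of $f_i^n$ as $s\to0$. These two points lie in different lobes, as $R_\theta$ hits $c$. For $0<j<n$ their $j$-th images lie in a common lobe, as $R_{d^j\theta}$ does not hit $c$. Thus their cyclic sequences of $n$ lobes differ in exactly one place. In particular, they lie in different cycles. Also, the two sequences cannot both have a period less than $n$. Indeed, after numbering the lobes, both would have zero Fourier coefficient at a primitive $n$-th root of unity.

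By Lemma \ref{l:adj}, the fixed points of $f_i^n$ near the parabolic cycle form the marked cycle and one cycle of period $n'$. So the lemma follows if both $p_i^\pm$ tend to the parabolic cycle.

\emph{Step 3: the limit of the landing points.} Suppose that a subsequence of $p_i^+$, say, converges to another fixed point $p$ of $f_0^n$. All other cycles of $f_0$ are repelling. Take a small disk $B$ about $p$ on which the local inverses of $f_i^n$ are contractions. Let $\sigma_i$ be the least $s$ with $\psi_i(se^{\pi i/8})\in\partial B$. Along a subsequence, $\psi_i(\sigma_i\omega)$ converges on $\Sigma^+$ to a map $\Psi$ with $\Psi(d^n\omega)=f_0^n(\Psi(\omega))$. It is nonconstant, and $\Psi(se^{\pi i/8})\to p$ as $s\to0$.

If $\sigma_i$ had a positive limit, then $R_\theta$ would land at $p$ for $f_0$. So $\sigma_i\to0$. Then $\Psi$ is univalent, and its image lies in the filled Julia set of $f_0$. Being open and invariant, the image lies in an immediate parabolic basin $U$.

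Let $\Phi:U\to\C$ be the Fatou coordinate of $f_0^n$. As $f_0^n$ has only one critical point in $U$, the map $\Phi$ is a covering over the complement of a single coset $\varphi+\Z$. The map $\Phi\circ\Psi$ is injective, because $f_0^n$ is injective on $\Psi(\Sigma^+)$ and $\Phi$ is injective on a petal. Choose a radial ray in $\Sigma^+$ whose image under $\Phi\circ\Psi$ misses $\varphi+\Z$. By Lindel\"of's theorem, its $\Psi$-image $\Gamma_0$ lands at $p$.

The curve $\Gamma_0$ projects to a simple essential loop in $\C/\Z$. In the complement of $\varphi$, this loop is homotopic to a horizontal circle near one end of the cylinder. Lift the homotopy to a family $\Gamma_\tau$, $0\le\tau\le1$, of invariant curves in $U$. The curve $\Gamma_1$ lies in the overlap of an attracting and a repelling petal, so both its ends tend to the parabolic point.

On the other hand, consider the tracks of the homotopy through a backward orbit in $\Gamma_0$. They are the images of one track under inverse branches of iterates of $f_0^n$, which continue along a fixed neighborhood of that track. These branches take values in $U$ and converge to $p\in\partial U$ at one point, hence everywhere. So $\Gamma_1$ accumulates at $p$, a contradiction.
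\end{proof}

\section{Strictly preperiodic critical points}\label{s:pre}

The \emph{state} of a word is the pair $(\ka_{k-1},\ka_{N-1})$. A state is \emph{split} if its two letters differ. A word is \emph{admissible} if its state is split, or if $k\ge2$ and its state is $(0,0)$. By (b) and (c), the words of all roots are admissible, and we consider only such words. A root with a split state is not renormalizable. Let $\mu_Y(\ka)$ be the sum of $[1/T]$ over the roots of $Y$ with word $\ka$.

\begin{lemma}\label{l:flip}
Suppose that $\mu_Y(\ka)\ne0$ and that $\ka'$ has a split state. If both words are primitive, or if $Y$ has no satellite points, then $\mu_Y(\ka')\ne0$.
\end{lemma}

\begin{proof}
Let $\chi=(x-y)\chi_1+u(y)\chi_2$ with $\chi_1,\chi_2\in\C[t,z_1,\dots,z_{N-1}]$. Suppose that on the slice $\chi$ is homogeneous of degree $(d-2)(N-1)-1$. Write $\chi(\ka)$ for its value at $t=1$, $z_j=\ka_j$. If there are no satellite points, then Lemmas \ref{l:trace}, \ref{l:T} and \ref{l:adj} give
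\begin{equation}\label{e:rel}
\sum_\ka\frac{\mu_Y(\ka)\,\chi(\ka)}{\bar u(\ka_1)\cdots\bar u(\ka_{N-1})}=0.
\end{equation}

We claim that \eqref{e:rel} holds for every $Y$ if $\chi$ vanishes on all non-primitive words. Identify the indices $k,\dots,N-1$ with $\Z/n$ so that $N-1$ becomes $0$. For each prime power $\ell^e$ exactly dividing $n$, let $\pi_\ell:\Z/n\to\Z/n$ erase the top base-$\ell$ digit of the component in $\Z/\ell^e$. These maps commute, fix $0$, and act on polynomials by $z_j\mapsto z_{\pi_\ell(j)}$. Replace $\chi_i$ by $\prod_\ell(1-\pi_\ell)\chi_i$. The values $\chi(\ka)$ do not change, since the new terms are values of $\chi$ on non-primitive words. The new $\chi_i$ vanish on each linear space $\{z_{j+n/\ell}=z_j\text{ for all }j\in\Z/n\}$. So Lemma \ref{l:adj} applies at satellite points too, which proves the claim.

Suppose first that $\ka'$ is obtained from $\ka$ by a \emph{move}: either the state is changed, or one letter outside the state is changed. By \eqref{e:rel}, it suffices to find $\chi$ that is nonzero at $\ka$ and vanishes on all words other than $\ka,\ka'$. We take a product with one factor for the state and one for each other position. At an ordinary position, a divisor of $r$ of degree $d-2$ singles out one letter, and one of degree $d-3$ singles out two letters. For $k=1$ the same works for the state, with a divisor of $r$ that is divisible by $y$.

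For $k\ge2$, the monomials $x^iy^j$ with $i\le d-2$, $j\le d-3$ form a basis of functions on the split states. The function supported at $(\alpha_1,\alpha_2)$ is a multiple of
$$\frac{r(x)}{x-\alpha_1}\cdot\frac{r(y)}{(y-\alpha_1)(y-\alpha_2)},$$
which involves the top monomial. Hence a polynomial $\chi_0$ of degree $\le2d-6$ can take arbitrary values on all split states but any given one. So for any state $\sigma$ and split state $\sigma'\ne\sigma$, some polynomial $(x-y)\chi_0$ or $(x-y)\chi_0+\bar u(y)$ is nonzero at $\sigma$ and vanishes on all states other than $\sigma,\sigma'$. It has degree $\le2d-5$. One more linear factor singles out $\sigma$ alone. After homogenizing, the product has the required degree. This settles the case of a move.

It remains to connect words by moves. If primitivity is not required, this is clear. Otherwise we must connect the primitive cyclic words by changing one letter at a time, keeping $\ka_n\ne0$ if $k=1$. This is trivial for $n=1$.

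Let $n\ge3$. If at least two letters differ from $\alpha$, change to $\alpha$ a letter that follows a longest run of $\alpha$'s (possibly empty). The new word has a unique longest run, so it is primitive. We arrive at a word with a single letter different from $\alpha$. This letter can be given any value other than $\alpha$. It can also be shifted, through a word with two adjacent such letters.

For $n=2$ and $d\ge4$, any primitive word is joined to $(0,\alpha)$ by making the second letter nonzero, the first letter $0$, and then the second letter $\alpha$. For $n=2$ and $d=3$, there is only one primitive word if $k=1$. If $k\ge2$, the factor $(x-y)(z_k-y)$ provides an extra move, between the values $(0,0,1)$ and $(1,1,0)$ of $(\ka_{k-1},\ka_k,\ka_{k+1})$.
\end{proof}

\begin{lemma}\label{l:all}
Let $\ka$ be a primitive word with a split state. Then every component of $S_{k,n}$ has a root with word $\ka$.
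\end{lemma}

\begin{proof}
Let $Y$ be the union of those components on which $\mu$ vanishes for all primitive words. By Lemma \ref{l:flip}, it suffices to show that $Y$ is empty. As $g$ has rational coefficients, $Y$ is invariant under $\operatorname{Aut}(\C)$, which acts on roots coefficientwise.

The sum of $[1/T]$ over all roots of $Y$ with primitive words is $0$. A non-renormalizable root contributes $1$. A renormalizable one has $p=n$ in Lemma \ref{l:T}, and contributes $(P^l_\gamma)'(\gamma)/A'_l(\gamma)$. Now $A_l\equiv\gamma^{2^l}$ modulo $2$ and $A_l=2\gamma+\cdots$. So $A_l/\gamma$ is irreducible over $\Q$ by Eisenstein's criterion, as observed by Goksel (see \cite{BEK}). Hence all its roots occur equally often. The sum of the above expression over these roots is $2^l$. Indeed, $A_l$ is monic of degree $2^l$, while $(P_\gamma^l)'(\gamma)$ has leading term $2^l\gamma^{2^l-1}$ and vanishes at $0$. Therefore $Y$ has no roots with primitive words.

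By Lemma \ref{l:seed}, $Y$ has no satellite points. By Lemma \ref{l:flip}, $\mu_Y$ then vanishes on all words. So every root of $Y$ has state $(0,0)$. By (d) and (e), $x^2=y^2$ at these roots, so $x=-y\ne0$. But then $f(y)-f(x)\sim2a_3y^3\ne0$. Thus $Y$ has no roots.
\end{proof}

\begin{theorem}\label{t:pre}
For $k\ge1$ the hypersurface $S_{k,n}$ is irreducible, except possibly when $d=3$ and $k=1$. Its image in the moduli space is always irreducible.
\end{theorem}

The exception occurs: for $d=3$, the curve $S_{1,2}$ is the pair of lines $v=\pm i$ (see \cite{Pa1}).

\begin{proof}
If $d\ge4$, or if $k=n=1$, there is a primitive word with a split state and no zeros. Lemmas \ref{l:all} and \ref{l:uniq} then give irreducibility. So let $d=3$.

Let $k=1$ and $n\ge2$. A root with word $(0,1,\dots,1)$ satisfies $v^2\sim-1$. By Lemma \ref{l:uniq} there is at most one root for each sign. They are exchanged by $(t,v)\mapsto(-t,-v)$, which is conjugation by $z\mapsto-z$. Hence all components have the same image in the moduli space.

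Let $k\ge2$. If $\ka_j=0$, then $z_j^2\sim(v-z_{j+1})/t$. For two points with letter $1$, the map $f$ multiplies their difference by $t^2(1+o(1))$. We use these two rules repeatedly.

Let $\ka^*$ be the word whose only zero is at $N-1$. Its roots have $y\sim\pm t^{1-n}$. For two roots with the same sign, \eqref{e:uniq} gives first $|z_j-z'_j|\le|t|^{-2(N-1-j)}|y-y'|$, and then $|t|^{2-n}|y-y'|\le|t|^{2-2n}|y-y'|$. So they coincide. If $S_{k,n}$ is reducible, it therefore has two components, each with one of these roots. Either component $Y$ is then invariant under $\operatorname{Aut}(\C)$, and $\mu_Y(\ka^*)=1$.

Here $\bar u(0)=-2$ and $\bar u(1)=1$. By \eqref{e:rel}, changing a letter $\ka^*_j$ with $j\le k-2$ to $0$ gives a word with $\mu_Y=2$. Changing $\ka^*_{k-1}$ to $0$ gives a word $\ka^{**}$ with $\mu_Y=1$; for this, use the factor $(x-y)+u(y)=x+2y-2t$. We get a contradiction in each of three cases.

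If $k\le n$, then roots with word $\ka^{**}$ are not renormalizable and have $y^2\sim-t^{4-2k}$. They come in complex conjugate pairs, so $\mu_Y(\ka^{**})$ is even.

If $k=n+1$, then roots with word $\ka^{**}$ have $x\sim-y$ and $y^2\sim t^{1-2n}(x-y)$. Hence $|x|=|t|^{1-2n}$ and $|D_n|=1$. They are renormalizable with $l=1$, $\gamma=-2$ and $[1/T]=2$. Again $\mu_Y(\ka^{**})$ is even.

If $k\ge n+2$, take the word with zeros at $n$ and $N-1$. It belongs to exactly two roots of $Y$. These have $z_n^2\sim-t^{2-2n}$ and $y^2\sim t^{1-2n}(z_n-y)$, whence $y^4\sim-t^{4-6n}$. The leading coefficient of $y$ is a primitive eighth root of unity. So such a root has at least four conjugates, a contradiction.
\end{proof}

\section{Collisions of critical orbits}

By symmetry we may assume that $s=m-n\ge0$. The set $C_{0,0}$ is the hyperplane $c=0$. The set $C_{1,1}$ is empty for $d=3$. For $d\ge4$ it is the irreducible family $v+z^2(z-c)^2q(z)$, with $q$ monic. In the remaining cases define
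$$F=z_m-c\ \ (n=0),\qquad F=\frac{f(x)-f(c)}{(x-c)^2}\ \ (n=1),\qquad F=\Delta(x,y)\ \ (n\ge2),$$
where now $x=z_{m-1}$ and $y=w_{n-1}$. Then $C_{m,n}$ is a union of components of $X=\{F=0\}\subset\Pc'$.

\begin{lemma}\label{l:node}
Outside a subset of codimension $2$ in $X$ we have $dF\ne0$, with one exception. For $n\ge2$, two smooth branches of $X$ may cross transversally along $\{c=z_p=0\}$, where $p$ divides $m-1$ and $n-1$.
\end{lemma}

\begin{proof}
Discard the parameters at which $f'$ vanishes to order $\ge3$ at $c$; they have codimension $2$ in the base. At the others, the variations $\dot f$ tangent to $\Pc'$ are the polynomials of degree $<d$ with $\dot f'(0)=0$, and with $\dot f'(c)=0$ if $c$ is a multiple critical point. Suppose that $F=0$ and $dF=0$.

\emph{Let $n=0$, or let $n=1$ and $x=c$.} If $c$ is a simple critical point, then $n=0$, and the invariant functional $dF=\beta_m+\delta'_c/f''(c)$ contradicts Lemma \ref{l:trans}. If $c\ne0$ is double, then $dF\ne0$ on the variation $\dot f=0$, $\dot c=1$. If $c=0$, take $\dot f=1-f'$, for which $\dot c=2$ and $\dot z_j=1$ for $j\ge1$. The value of $dF$ is $-1$ for $n=0$, and $f'''(0)/3$ for $n=1$. So this case does not occur.

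\emph{Let $n\ge1$ and $x\ne y$.} The variation of $z_m-w_n$ is an invariant functional without derivatives, so it is zero by Lemma \ref{l:trans}. One of $x,y$ is not periodic, say $x$; the other case is the same. The term $\delta_x$ must cancel. So $x=w_j$ for some $j<n-1$, and $(f^{n-1-j})'(w_{j+1})=1$, where $w_{j+1}=w_n$. Thus $0$ and $c$ land on a parabolic cycle.

\emph{Let $n\ge2$ and $x=y$.} Then $x$ is critical, and $dF$ is an invariant functional containing $\delta'_x$. By Lemma \ref{l:trans}, $x$ is a multiple critical point equal to $0$ or $c$.

In both surviving cases, $0$ and $c$ have finite orbits. Let $W$ be an irreducible set of such parameters with $\dim W\ge d-3$. On a finite cover of $W$, label the roots $c_1,\dots,c_{d-3}$ of $b$, and put $\Theta=(f(c_j)-c_j)_j$. Let $M$ be the largest escape rate of a critical point. By \cite{BH}, $M$ is a proper function. For large $M$, the critical points and the filled Julia set are $O(e^M)$, while the largest critical value is comparable to $e^{dM}$. Hence $\Theta$ is proper, so $\dim W=d-3$ and $\Theta$ is onto $\C^{d-3}$.

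A zero of $\Theta$ is postcritically finite, so $W$ has no persistent parabolic cycle. Where all coordinates of $\Theta$ are equal and large, all the $c_j$ escape. So $b(0)b(c)\ne0$ at a generic point of $W$. At such a point, therefore, $n\ge2$ and $x=y=c=0$. Let $p$ be the period of $0$.

The differentials $dc=-2\delta''_0/f'''(0)$ and $dz_p=\beta_p$ are independent. Otherwise, evaluating on $1-f'$ gives $dc=2\,dz_p$, and the invariant functional $\beta_p+\delta''_0/f'''(0)$ contradicts Lemma \ref{l:trans}. Modulo the ideal $(c,z_p)^3$ we have $x\equiv y\equiv z_p$ and $F\equiv d\,b(0)\,z_p(z_p-c)$. This is a transversal crossing.
\end{proof}

Hence, outside codimension $2$, every polynomial is adjoint if $n\le1$. If $n\ge2$, every polynomial in the ideal $(c,z_s)$ is adjoint, since $p\mid s$.

\begin{theorem}\label{t:coll}
Unless $d=3$ and $m=n=1$, the set $C_{m,n}$ is an irreducible hypersurface.
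\end{theorem}

\begin{proof}
Choose $g$ with $g'(1)=0$, with simple critical points, and with critical values of distinct moduli. Put $\gamma=g(1)\ne0$, so that $w_1=v+\gamma t^d$ on the slice. For $n\ge2$, let $\Omega$ be the set of $d^{n-1}$-th roots of unity that are not $d^{n-2}$-th roots of unity. Let $Y$ be a component of $X$. We show that $Y$ contains all roots of $F$. For $n\ge1$ these roots will have $x\ne y$, so that $X=C_{m,n}$.

\emph{Let $s=0$}, so that $n\ge2$. Give $t$ weight $1$ and $v$ weight $d$. The top weighted part of $F$ is $t^{de}\Pi(v/t^d)$, where $e=\deg_vF$ and $\Pi$ has the simple roots $\gamma/(\omega-1)$, $\omega\in\Omega$. Each root $\xi$ of $\Pi$ gives one root $v\sim\xi t^d$ of $F$, with $F_v\sim t^{d(e-1)}\Pi'(\xi)$. Apply Lemma \ref{l:trace} to $h=v^jc^{\,d(e-1-j)-1}$ for $j\le e-2$. We get $\sum\xi^j/\Pi'(\xi)=0$, the sum being over the roots of $Y$. By Lemma \ref{l:grid}, $Y$ contains all the roots.

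\emph{Let $s\ge1$.} At a root we have $z_{m+1}=w_{n+1}$. If $|v|>|t|$, then $|z_{m+1}|=|v|^{d^m}>|w_{n+1}|$. So $|v|\le|t|$ and $|w_{n+1}|=|t|^{d^{n+1}}$. Let $j$ be the least index with $|z_j|>|t|$. Then $|z_j|\le|t|^d$ and $|z_j|=|t|^{d^{j-s}}$, so $j=s+1$. Thus $z_1,\dots,z_{s-1}$ have letters $\ka_1,\dots,\ka_{s-1}$, and $\xi=[z_s/t]$ is defined. The orbit of $0$ is unbounded. By Lemma \ref{l:exp}(2), $|D_i|>1$ for $0<i<s$, and so $\partial_vz_s\sim D_{s-1}$.

View $F$ as a polynomial in $t,z_s,v$. Its top homogeneous part is $t^e\Pi(z_s/t)$, where $\Pi$ is monic of degree $e$ and $\deg_vF=d^{s-1}e$. Explicitly, for $n=0$, $n=1$ and $n\ge2$ respectively,
$$\Pi(\xi)=\xi-1,\qquad \frac{g(\xi)-\gamma}{(\xi-1)^2},\qquad \prod_{\omega\in\Omega}\bigl(g(\xi)-\omega\gamma\bigr).$$
By the choice of $g$, these polynomials have simple roots. At a root of $F$ we have $\Pi(\xi)=0$ and $F_v\sim t^{e-1}\Pi'(\xi)D_{s-1}$.

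Apply Lemma \ref{l:trace} to $h=z_1\cdots z_{s-1}\chi$. Here $\chi$ is a monomial of degree $(d-2)(s-1)+e-2$ in $c,z_1,\dots,z_s$, of degree $\le d-2$ in each of $z_1,\dots,z_{s-1}$. If $n\ge2$, then $e>2$, so $\chi\in(c,z_s)$ as required. By Lemma \ref{l:grid} and \eqref{e:two}, the number of roots of $Y$ with given $\ka_1,\dots,\ka_{s-1},\xi$ equals $\lambda2^\nu$. Here $\lambda\ne0$ is a constant and $\nu$ is the number of zero letters. Taking $\nu=0$ shows that $\lambda$ is a positive integer. So $Y$ has $\lambda d^{s-1}e\ge\deg_vF$ roots, and $Y=X$.
\end{proof}

\section{Rational maps and special curves}

Theorems \ref{t:per}, \ref{t:pre} and \ref{t:coll} prove parts (1) and (2) of the Main Theorem. We now deduce part (3).

\begin{theorem}\label{t:rat}
For $d\ge3$, the rational maps of degree $d$ with a marked critical point of type $(k,n)$ form an irreducible subset of the moduli space.
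\end{theorem}

\begin{proof}
For the types $(0,1)$ and $(1,1)$, put the critical orbit in $\{0,\infty\}$; the conditions become linear in the coefficients. For the other types, normalize $z_0=0$ and $z_1=\infty$. Then $f=P/(z^2Q)$ with $\deg P\le d$ and $\deg Q\le d-2$. If $n=1$, normalize also $z_k=1$ and impose the linear condition $P(1)=Q(1)$. The pairs $[P:Q]$ form a projective space $\PP$. The closure $W$ of any component of our locus is a hypersurface in $\PP$.

For $\eta\ne0,1$, let $\Lambda_\eta\subset\PP$ be the linear subspace of maps
$$f=\eta+\epsilon\,\frac{(z-\eta)^d}{z^2Q}.$$
It has positive dimension, so $W$ meets it in codimension at most one. Outside the hyperplanes $\epsilon=0$ and $Q(\eta)=0$, its members are conjugate to polynomials of degree $d$, with $\eta$ in the role of infinity. We claim that for generic $\eta$ neither hyperplane lies in $W$.

A generic point of the first hyperplane is the constant map $\eta$, and its numerator and denominator have no common zero at $\eta$ or $\infty$. Every nearby map in $\PP$ sends $\infty$ into a small disk about $\eta$, which it maps compactly into itself. So $0$ is attracted to a fixed point near $\eta$. It cannot land on a cycle of period $n\ge2$, or on the point $1$. A generic point of the second hyperplane, for generic $\eta$, is conjugate to a generic polynomial of degree $d-1\ge2$, and the only common zero is $\eta$. The orbit of $0$ is infinite and misses $\eta$. So $z_{k+n}\ne z_k$ for all nearby maps. This proves the claim.

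Letting $\eta$ vary, we see that $W$ contains a hypersurface of the moduli space of polynomials. It satisfies $z_{k+n}=z_k$. By part (1) of the Main Theorem, it is dense in the image of some $S_{k',n'}$ with $k'\le k$ and $n'\mid n$. Hence $W$ contains any given polynomial $f_0\in S_{k',n'}$ from the slice of Section \ref{s:per} with large $t$.

For $f_0$, the critical point $0$ is simple, the free critical point escapes, and the marked cycle is not parabolic. Consider a nearby rational map with $z_{k+n}=z_k$. Its point $z_k$ lies on the continuation of the marked cycle. If $k'\ge1$, the map is locally injective along this cycle, so its type is $(k',n')$. If $k'=0$, the return map near $0$ has the form $z_{n'}+\lambda z^2+\cdots$, with $z_{n'}$ small and $\lambda$ bounded away from $0$. Its critical orbit is infinite unless $z_{n'}=0$, so the type is again $(k',n')$. Therefore $(k',n')=(k,n)$.

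Thus all components $W$ pass through the same point $f_0$. The differential of $z_{k+n}-z_k$ is nonzero there, by the proofs of Theorem \ref{t:per} and Lemma \ref{l:adj}. So there is only one component.
\end{proof}

Finally we return to cubic polynomials.

\begin{corollary}\label{c:special}
The special curves in the moduli space of cubic polynomials with marked critical points are exactly the following: the symmetric line, the images of the curves $S_{k,n}$ for either critical point, and the images of the curves $C_{m,n}$ with $(m,n)\ne(1,1)$. The connectedness locus of each of them is connected.
\end{corollary}

\begin{proof}
By \cite{FG,GY}, an irreducible curve is special if and only if it is the symmetric line or a critical orbit relation holds identically on it. The Main Theorem now gives the list.

For the symmetric line, connectedness is proved in \cite{BOSTV}. Any other curve in the list is the image of the normalization $C$ of a component of $S_{k,n}$ or $C_{m,n}$. On $C$, the largest critical escape rate $M$ is the escape rate of one fixed marked critical point. So $M$ is proper, and harmonic where it is positive. We have seen that the curves are smooth where $M>0$.

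The wringing deformation \cite{BH} of a map $f$ with $M(f)>0$ is a holomorphic family $f_\tau$, $\operatorname{Re}\tau>0$, with $f_1=f$. It preserves critical orbit relations, and $M(f_\tau)=\operatorname{Re}\tau\cdot M(f)$. Thus $M$ has no critical points in $\{M>0\}$. For each $\varepsilon>0$, the compact set $\{M\le\varepsilon\}$ is therefore a deformation retract of the connected surface $C$. The connectedness locus $\{M=0\}$ is the nested intersection of these continua, so it is connected.
\end{proof}

\end{document}
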